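# Large solutions of wave and Klein–Gordon equations on hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the long time behavior of large solutions to semilinear wave and Klein–Gordon equations on real hyperbolic spaces of dimension $n\ge2$, without any symmetry assumption. Every bounded solution splits into a free wave, finitely many nonradiative solutions and a remainder which concentrates at the bottom of the spectrum. Unlike Euclidean solitons, the localized parts always come to rest: the solution scatters outside every cone $r\le\varepsilon t$. In dimensions 2 and 3, for a generic smooth nonlinearity $F(x,u)$, the localized parts are stationary. An explicit breather shows that genericity is needed.

## 1. Introduction

For the Euclidean Klein–Gordon equation $\partial_t^2u-\Delta u+u=F(u)$, the soliton resolution conjecture predicts that a global solution with bounded energy norm eventually splits into a free wave and finitely many solitary waves. By Lorentz invariance, these may travel at any speed less than 1. Such a description is known near the ground state energy [NS], for radial solutions with damping [BRS], and for radial solutions of the energy critical wave equation [DKM, JL].

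At large energy, weaker statements have been proposed. For Schrödinger equations in high dimensions, Tao [Tao] decomposed bounded solutions into radiation and finitely many pieces attracted by a compact set. A related conjecture asks for scattering away from finitely many velocities [HJW]. Komech [K] conjectured that, for generic equations without symmetries, only stationary states survive. A version of this is proved in [KK] for a nonlinearity concentrated at a point.

On the hyperbolic space $\mathbb H^n$, dispersion is stronger. Anker and Pierfelice [AP] obtained a wide range of Strichartz estimates for the equations
$$\partial_t^2u+D^2u=F(x,u),\qquad D=\sqrt{-\Delta-\rho^2+\kappa^2},\qquad \rho=\tfrac{n-1}2,\quad\kappa>0,\tag{1}$$
and deduced small data global existence for powers arbitrarily close to 1. The wave equation is the case $\kappa=\rho$. Further small data results are found in [Ta, MT, APV, SSW, DW]. Large solutions have been treated in the defocusing case [SS, LOS] and, for the Schrödinger equation, below the ground state [BD]. The focusing equation (1) has stationary solutions and standing waves [MS], so that scattering fails in general. To our knowledge, the behavior of general nonscattering solutions of (1) had not been described.

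In the present paper $u$ takes values in $\mathbb R^m$ and $F$ is locally Lipschitz, with $F(x,0)=0$ and
$$|\partial_uF|+|u|^{-1}|\nabla_xF|\le C_F\,V(u),\qquad V(u)=|u|^{\gamma_0-1}+|u|^{\gamma-1}.\tag{2}$$
Here $1<\gamma_0\le\gamma<\infty$, and $\gamma\le\frac n{n-2}$ if $n\ge3$. This covers all powers on $\mathbb H^2$, the cubic equation on $\mathbb H^3$, and powers close to 1 in every dimension. Write $\vec u=(u,\partial_tu)$ and $\mathcal H=H^1\times L^2$, and let $r$ be the distance to an origin $o$. A solution is *bounded* if $\vec u(t)$ stays bounded in $\mathcal H$.

The paper is organized as follows. Section 2 collects dispersive estimates. In Section 3 we attach a free wave $u_+$ to every bounded solution on $[0,\infty)$. We show that any sequence $t_k\to\infty$ has a subsequence along which
$$\vec u(t_k)=\vec u_+(t_k)+\sum_{j=1}^J\vec U_j(0)\circ g_{j,k}^{-1}+\vec R_k .$$
The $g_{j,k}$ are isometries and the $U_j$ are solutions which neither receive nor emit radiation. The remainder tends to 0 in $L^p$ for $2<p<\frac{2n}{n-2}$, and in energy away from the bottom of the spectrum (Theorem 3.4).

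Section 4 contains the main new ingredient, a Liouville theorem which forbids nonradiative solutions to move. In Section 5 we deduce that
$$\lim_{t\to\infty}\|\vec u(t)-\vec u_+(t)\|_{H^1\times L^2(\{r>\varepsilon t\})}=0\qquad\text{for every }\varepsilon>0\tag{3}$$
(Theorem 5.1). Thus **every soliton on $\mathbb H^n$ has asymptotic speed zero, whatever the nonlinearity**. On $\mathbb R^n$, any boosted soliton violates (3). For focusing powers, with $\gamma\le5$ if $n=2$, boundedness is automatic: a solution either blows up in finite time or satisfies all of the above.

In Section 6 we ask whether the $U_j$ are stationary for real valued solutions. We exhibit a breather on $\mathbb H^2$, so the answer is no in general. We then prove that the answer is yes for generic smooth $F(x,u)$ in dimensions 2 and 3 (Theorem 6.2).

Three points are left open. We do not classify the nonradiative solutions for pure powers, as our generic nonlinearities depend on $x$. We do not exclude that $\vec R_k$ keeps some energy at the bottom of the spectrum, in the region $r=o(t)$. Finally, we do not treat $\frac n{n-2}<\gamma<\frac{n+2}{n-2}$.

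## 2. Dispersive estimates

We use the Sobolev spaces $H^{s,p}$ and their embeddings as in [AP, Appendix B]. Equip $\mathcal H$ with the norm $(\|Df\|_2^2+\|g\|_2^2)^{1/2}$, for which the free evolution $\mathcal W(t)$ is unitary. Set
$$D_0=\sqrt{-\Delta-\rho^2},\qquad S(t)=\frac{\sin tD}D,\qquad S_0(t)=\frac{\sin tD_0}{D_0}.$$
For $2<q<\infty$, let $\beta=\frac12-\frac1q$, $\alpha=(n-1)\beta$ and $\sigma=(n+1)\beta$. Tataru [Ta, Theorem 3] (see also [SSW, §4]) proved that
$$\|S_0(t)\|_{H^{s,q'}\to H^{s+1-\sigma,q}}+\|\cos tD_0\|_{H^{s,q'}\to H^{s-\sigma,q}}\lesssim(1+|t|)\,|\sinh t|^{-\alpha}.\tag{4}$$
Part (i) of the next lemma is essentially the dispersive estimate of [AP, §4].

**Lemma 2.1.** *Assume $\alpha<1$. Let $\delta=\alpha/2$, and let $\ell(t)=|t|^{-\alpha}$ for $|t|\le1$ and $\ell(t)=|t|^{-3/2}$ for $|t|\ge1$.*

(i) $\|S(t)\|_{H^{s,q'}\to H^{s+1-\sigma,q}}\lesssim\ell(t)$.

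(ii) *If $p\ge q$, $H^{1-\sigma,q}\subset L^p$ and $\varphi$ is $\delta$-Lipschitz on $\mathbb H^n$, then $\|e^\varphi S(t)e^{-\varphi}\|_{L^{q'}\to L^p}\lesssim\ell(t)$.*

(iii) *If $\chi$ is smooth, even, zero near $0$ and equal to $1$ near infinity, then*
$$\|\chi(D_0)\cos tD\|_{H^{\sigma/2,q'}\to H^{-\sigma/2,q}}\lesssim|t|^{-\alpha}(1+|t|)^{-3}.$$

*Proof.* Let $t>0$. Integrating by parts in the classical identity $S(t)=\int_0^tJ_0(\kappa\sqrt{t^2-s^2})\cos sD_0\,ds$ gives
$$S(t)=S_0(t)-\kappa\int_0^t\frac{J_1(\kappa\sqrt{t^2-s^2})}{\sqrt{t^2-s^2}}\,s\,S_0(s)\,ds.$$
Since $|J_1(z)/z|\lesssim(1+z)^{-3/2}$, (i) follows from (4).

For (ii), let $A_i=\{i\delta\le\varphi<(i+1)\delta\}$. By finite propagation speed, $1_{A_i}S_0(s)1_{A_j}=0$ unless $|i-j|\le s+1$. As $q'\le p$, summing the blocks gives
$$\|e^\varphi S_0(s)e^{-\varphi}\|_{L^{q'}\to L^p}\lesssim(1+s)^2e^{\delta s}(\sinh s)^{-\alpha},$$
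and we conclude as before.

For (iii), differentiate the classical identity in $t$. It shows that the Fourier transform of $\chi(\lambda)\cos t\sqrt{\lambda^2+\kappa^2}$ consists of two point masses at $s=\pm t$ and a function bounded by $C(1+t)$. By nonstationary phase, this function is $O(t^{-\infty})$ for $|s|\le ct$ and $t\ge1$. Integrate it against $\cos sD_0$ and use (4). ∎

Let $n_*=\max(n,3)$. After weakening (2), we may assume $\gamma_0\le1+\frac2{n_*}$, and $\gamma=\frac n{n-2}$ if $n\ge3$, $\gamma\ge3$ if $n=2$. From now on we fix $q$ so close to 2 that $\beta<\min(\frac1{100},\frac{\gamma_0-1}2)$, $\sigma<1$, $q\le\gamma_0q'$ and
$$H^{1-\sigma,q}\subset Y:=L^{\gamma_0q'}\cap L^{\gamma q'}.$$
For $n\ge3$, this embedding reduces to $\frac{(n-2)\beta}n\ge\frac\beta n$. Both exponents of $Y$ lie in $(2,\frac{2n}{n-2})$.

Let $\mathcal F$ be the class of nonlinearities satisfying (2) with a fixed constant. It is invariant under isometries and compact for locally uniform convergence. We write $F(f)$ for $x\mapsto F(x,f(x))$. Implicit constants may depend on a bound $M$ for the energy norms.

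**Lemma 2.2.** *Let $F\in\mathcal F$ and $\|f\|_{H^1},\|g\|_{H^1}\lesssim M$. For measurable $A\subset\mathbb H^n$ and $\omega\ge0$, and for some $c>0$,*
$$\|F(f)-F(g)\|_{2}\lesssim\|f-g\|_{H^1},\qquad\|F(f)\|_{H^{n\beta,q'}}\lesssim1,\tag{5}$$
$$\|F(f)-F(g)\|_{q'}\lesssim\|f-g\|_Y,\qquad\|\omega F(f)\|_{L^{q'}(A)}\lesssim\|f\|_{Y(A)}^{\gamma_0-1}\|\omega f\|_{Y(A)},\tag{6}$$
$$\|f\|_{Y(A)}\lesssim\sup_{x\in A}\|f\|^c_{L^2(B(x,1))},\qquad\|f\|_{Y(A)}\lesssim\sup_x|A\cap B(x,1)|^c.\tag{7}$$
*The bounds (7) also hold in $L^p(A)$ for $2<p<\frac{2n}{n-2}$.*

*Proof.* The first bound holds because $V(f)\in L^\infty+L^{n_*}$. For the second, split $F$ smoothly into parts supported in $|u|\le2$ and in $|u|\ge1$. Both parts of $F(f)$ are bounded in $L^2$. They are also bounded in $H^{1,a}$, with $\frac1a-\frac12=\frac{\gamma_0-1}2$ and $\frac1{n_*}$ respectively, and we interpolate.

Estimate (6) is Hölder's inequality. For (7), cover $\mathbb H^n$ by balls $B_i$ of radius $\frac12$ with bounded overlap. Then
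$$\|f\|^p_{L^p(A)}\lesssim\sup_i\|f\|^{p-2}_{L^p(A\cap B_i)}\|f\|_{H^1}^2,$$
and we use the Hölder and Sobolev inequalities on $B_i$. ∎

By (5), equation (1) is locally well posed in $\mathcal H$, with uniqueness among bounded solutions. We also need the following Strichartz estimate for free waves [AP, §5]:
$$\|u\|_{L^2(\mathbb R;H^{1-\sigma/2,q})}+\|\partial_tu\|_{L^2(\mathbb R;H^{-\sigma/2,q})}\lesssim\|\vec u(0)\|_{\mathcal H}.\tag{8}$$
Free waves thus belong to $L^2(\mathbb R;Y)$. They are uniformly continuous in $Y$, so they tend to 0 in $Y$. Consequently, for $\phi\in\mathcal H$, $|t_k|\to\infty$ and arbitrary isometries $g_k$,
$$(\mathcal W(t_k)\phi)\circ g_k\rightharpoonup0\quad\text{in }\mathcal H.\tag{9}$$

## 3. Asymptotic decomposition

**Lemma 3.1.** *If $u$ is a bounded solution on $[0,\infty)$, then $\mathcal W(-t)\vec u(t)$ has a weak limit $\phi_+$ as $t\to\infty$. The free wave $u_+$ with data $\phi_+$ satisfies*
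$$u(t)=u_+(t)-\int_t^\infty S(t-s)F(u(s))\,ds.$$

*Proof.* The free wave with data $\vec u(T)$ at time $T$ equals $u(t)+\int_t^TS(t-s)F(u(s))\,ds$. By Lemma 2.1, it converges in $Y$ for each $t$ as $T\to\infty$. Its data at time 0 are bounded, and they therefore have only one weak limit point. ∎

**Definition 3.2.** A bounded solution $U$ on $\mathbb R$ is *nonradiative* if $\mathcal W(-t)\vec U(t)\rightharpoonup0$ as $t\to\pm\infty$.

By Lemma 3.1 and time reversal, this amounts to
$$U(t)=\int_{-\infty}^tS(t-s)F(U(s))\,ds=-\int_t^\infty S(t-s)F(U(s))\,ds.\tag{10}$$
For a free wave $\Psi$ of finite energy, the quantity $\langle\partial_tU,\Psi\rangle-\langle U,\partial_t\Psi\rangle$ then tends to 0 at $\pm\infty$. Hence
$$\int_{-\infty}^\infty\langle F(U(t)),\Psi(t)\rangle\,dt=0.\tag{11}$$
By (9), every solution whose orbit is precompact modulo isometries is nonradiative.

A *limit nonlinearity* of $F$ is a locally uniform limit of functions $F(g_kx,u)$, where the $g_k$ are isometries.

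**Lemma 3.3.** *Let $u$ be a solution on $[0,\infty)$ bounded by $M$.*

(i) *Let $U_k$ be nonradiative solutions bounded by $M$, with nonlinearities $F_k\in\mathcal F$. Along a subsequence, $F_k\to F'$ and $\vec U_k(t)\rightharpoonup\vec U(t)$ for all $t$, where $U$ is nonradiative for $F'$.*

(ii) *The same conclusion holds for $U_k(t,x)=u(t_k+t,g_kx)$, whenever $t_k\to\infty$.*

(iii) *A nonzero nonradiative solution bounded by $M$ satisfies $\|\vec U(0)\|_{\mathcal H}\ge c_0(M)>0$.*

(iv) $\sup_{t\ge0}\|u(t)\|_{Y(\{r>t+a\})}\to0$ *as* $a\to\infty$.

*Proof.* In (i) and (ii), we may assume that $\vec U_k(0)$ converges weakly and that $U_k\to U$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$. Then $F_k(U_k(t))\rightharpoonup F'(U(t))$ in $L^2$ and in $L^{q'}$, so Duhamel's formula passes to the limit. As $\ell\in L^1$, the integrals in (10) converge weakly. This proves (i). In (ii), the free waves in Duhamel's formula and in Lemma 3.1 disappear by (9).

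For (iii), let $y(T)=\sup_{|t|\le T}\|U(t)\|_Y$. By Lemma 2.1 and (6), $y\lesssim\|\vec U(0)\|_{\mathcal H}+y^{\gamma_0}$. If the data are small, then $y(\infty)$ is small by continuity. But (10) gives $y(\infty)\lesssim y(\infty)^{\gamma_0}$, so $U=0$.

For (iv), apply the same continuity argument to $\sup_{0\le t\le T}\|u(t)\|_{Y(\{r>t+a\})}$, using finite propagation speed. The contribution of the free wave tends to 0 as $a\to\infty$, because the data can be approximated by compactly supported ones. ∎

**Theorem 3.4.** *Let $u$ be a solution of (1) on $[0,\infty)$ bounded by $M$, and let $t_k\to\infty$. After extraction of a subsequence, there exist*

- *nonzero nonradiative solutions $U_1,\dots,U_J$, with $0\le J\le M^2/c_0^2$, associated with limit nonlinearities $F_j$ of $F$,*
- *isometries $g_{j,k}$ with $d(g_{i,k}o,g_{j,k}o)\to\infty$ for $i\neq j$,*

*such that, for every $t\in\mathbb R$, the remainder*
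$$\vec R_k(t)=\vec u(t_k+t)-\vec u_+(t_k+t)-\sum_j\vec U_j(t)\circ g_{j,k}^{-1}$$
*satisfies*
$$\|R_k(t)\|_{L^p}\to0\quad\Big(2<p<\tfrac{2n}{n-2}\Big),\qquad\|1_{[\lambda,\infty)}(D_0)\vec R_k(t)\|_{\mathcal H}\to0\quad(\lambda>0).$$

*Proof.* We select the sequences $g_{j,k}$ one at a time. Each must diverge from the previous ones and produce a nonzero limit $U_j$ in Lemma 3.3(ii). Asymptotic orthogonality gives $\sum\|\vec U_j(0)\|^2_{\mathcal H}\le M^2$, so the process stops by Lemma 3.3(iii).

At that point $R_k(t)\circ g_k\rightharpoonup0$ for every $t$ and every sequence $g_k$. Indeed, after extraction, $g_k$ either stays at bounded distance from some $g_{j,k}$ or diverges from all of them. The $L^p$ convergence now follows from (7).

For the last claim we may take $t=0$. We use the double Duhamel argument, as in [Tao]. Set
$$\Phi_k(s)=1_{s>-t_k}F(u(t_k+s))-\sum_jF_j(U_j(s))\circ g_{j,k}^{-1}.$$
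For each $s$, $\Phi_k(s)\to0$ in $L^{q'}$. To see this, use (6) and approximate each $U_j(s)$ by a compactly supported function. By (5), $\Phi_k(s)$ is bounded in $H^{n\beta,q'}$, uniformly in $s$. Since $\sigma/2<n\beta$, it tends to 0 in $H^{\sigma/2,q'}$.

Let $\vec R_k=\vec R_k(0)$ and $\vec R'_k=\vec R_k+\mathcal W(t_k)(\phi_+-\vec u(0))$. As weakly convergent integrals,
$$\vec R_k=-\int_0^\infty\mathcal W(-s)(0,\Phi_k(s))\,ds,\qquad\vec R_k'=\int_{-\infty}^0\mathcal W(-s)(0,\Phi_k(s))\,ds.$$
With $\chi\ge0$ as in Lemma 2.1(iii), we get
$$\langle\chi(D_0)\vec R_k,\vec R_k'\rangle_{\mathcal H}=-\int_0^\infty\!\!\int_{-\infty}^0\big\langle\Phi_k(s),\chi(D_0)\cos((s-s')D)\,\Phi_k(s')\big\rangle\,ds'\,ds.$$
This tends to 0 by dominated convergence. Moreover $\mathcal W(-t_k)\vec R_k\rightharpoonup0$, by Lemma 3.1 and (9). We may therefore replace $\vec R_k'$ by $\vec R_k$ on the left. ∎

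## 4. A Liouville theorem

Use upper half-space coordinates $(y,e^{-b})\in\mathbb R^{n-1}\times(0,\infty)$. The Busemann function $b$ is 1-Lipschitz. Given $v>0$, we set
$$\psi=b-vt .$$

**Theorem 4.1.** *For every $M$ there is $\varepsilon_1>0$ with the following property. Let $U$ be a nonradiative solution bounded by $M$, with $F\in\mathcal F$. If, for some $v>0$,*
$$\sup_{t\in\mathbb R}\|U(t)\|_{Y(\{b>vt\})}\le\varepsilon_1,$$
*then $U=0$.*

As in proofs of the absence of embedded eigenvalues [FH], we first show that $U$ decays faster than any exponential, and then apply a Carleman estimate. On $\mathbb R^n$, the exponential tail of a moving soliton blocks the first step. The next proposition shows that this tail is absent on $\mathbb H^n$.

**Proposition 4.2.** *Let $0<v<1$, let $U$ be nonradiative and let $f=F(U)$. Assume that*

(a) $\sup_t\|(1+e^{\delta_1\psi})f(t)\|_{2}<\infty$ *for some* $\delta_1>0$,

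(b) $\langle b\rangle^{-1}e^{p\psi}f\in L^2(\mathbb R\times\mathbb H^n)$ *for all* $0<p<p_0$.

*Then $\langle b\rangle^{-1}e^{p\psi}U\in L^2(\mathbb R;H^1)$ for all $0<p<p_0$. Moreover there are $p_1$ and $C$, depending only on $n,\kappa,v$, such that for $p_1\le p<p_0$*
$$\|\langle b\rangle^{-1}e^{p\psi}U\|_{L^2H^1}\le Cp^{-1/2}\|\langle b\rangle^{-1}e^{p\psi}f\|_{L^2L^2}.\tag{12}$$

*Proof of Theorem 4.1.* ▸ *Assume $v\ge1$.* Let $y(a)=\sup_t\|U(t)\|_{Y(\{\psi>a\})}$. The region $\{\psi>a\}$ contains the causal past of each of its points. Hence (10) and (6) give $y(a)\lesssim y(a)^{\gamma_0}$, and $y(a)=0$ as soon as $y(a)$ is small. In particular $y(0)=0$. By (7), $y(a)=0$ implies $y(a-h)\lesssim h^c$. Thus $y(a-h)=0$ for a fixed small $h>0$, and $U=0$ by iteration.

▸ *Assume $0<v<1$.* The weight $\varphi=\delta\min(\psi,R)$ is $\delta$-Lipschitz in $x$ and nonincreasing in $t$. Apply Lemma 2.1(ii) to the first formula in (10), and use (6) on $\{\psi>0\}$. This gives
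$$\sup_t\|e^\varphi U(t)\|_Y\lesssim1+\varepsilon_1^{\gamma_0-1}\sup_t\|e^\varphi U(t)\|_Y.$$
If $\varepsilon_1$ is small, letting $R\to\infty$ shows that $\|U(t)\|_{L^2(B(x,1))}\lesssim e^{-\delta\psi(t,x)}$.

By (5), (10) and Lemma 2.1(i), $U(t)$ is also bounded in $H^{1-\beta,q}$. Hence it is bounded in $L^a$ for some $a>n_*(\gamma-1)$. By interpolation, there is $\delta_1>0$ such that
$$\|V(U(t))\|_{L^{n_*}(B(x,1))}\lesssim\min(1,e^{-\delta_1\psi(t,x)}).$$
Summing Sobolev inequalities over unit balls, we obtain, uniformly in $t$,
$$\|(1+e^{\delta_1\psi})V(U(t))\,h\|_2\lesssim\|h\|_{H^1}.\tag{13}$$

Since $|f|\lesssim V(U)|U|$, (a) holds. So does (b) with $p_0=\delta_1$, because $\langle b\rangle^{-1}e^{p\psi}\lesssim\langle t\rangle^{-1}(1+e^{\delta_1\psi})$ for $0<p<\delta_1$. If (b) holds for some $p_0$, then Proposition 4.2 and (13) show that it holds for $p_0+\delta_1$. Hence it holds for every $p_0$.

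Finally, let $z=\langle b\rangle^{-1}e^{p\psi}U$. By (12) and (13), $\|z\|_{L^2H^1}\lesssim p^{-1/2}\|z\|_{L^2H^1}<\infty$. For large $p$, this forces $U=0$. ∎

*Proof of Proposition 4.2.*

**Step 1: Laplace transform.** Let $\tilde h(b,\eta)$ denote the Fourier transform in $y$ of $e^{\rho b}h$. The map $h\mapsto\tilde h$ is unitary onto $L^2(db\,d\eta)$ and turns $D_0^2$ into
$$H=-\partial_b^2+Q,\qquad Q=|\eta|^2e^{-2b}.$$
The $H^1$ norm becomes equivalent to $\|\tilde h\|+\|\partial_b\tilde h\|+\|Q^{1/2}\tilde h\|$.

For $\zeta=\tau+ipv$ with $0<p<p_0$, let $\hat f(\zeta)=\int e^{i\zeta t}\tilde f(t)\,dt$. By (b), the function
$$\Theta(\zeta)=\langle b\rangle^{-1}e^{-i\zeta b/v}\hat f(\zeta)$$
is holomorphic with values in $L^2$, and $\int\|\Theta\|^2d\tau=2\pi\|\langle b\rangle^{-1}e^{p\psi}f\|^2$. Set
$$\mu=\sqrt{\kappa^2-\zeta^2}\quad(\operatorname{Re}\mu>0),\qquad\Lambda(\zeta)=(1-v^2)(\tau^2+p^2)-\kappa^2.$$
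Writing $\mu=p+i\xi$ shows that $\operatorname{Re}\mu=p$ exactly when $\Lambda=0$. Checking the sign on each side, $\Lambda$ has the sign of $p-\operatorname{Re}\mu$.

Let $h\in C_c^\infty(\mathbb R\times\{\eta\ne0\})$. As $U$ is nonradiative,
$$\langle\tilde U(t),h\rangle=\int_{-\infty}^t\langle\tilde f(s),S(t-s)h\rangle\,ds,$$
where the pairing is bilinear. By Lemma A.1, $(1+e^{-Nb})S(t)h$ is bounded in $L^2$, uniformly in $t$, for every $N>0$. This is where the curvature enters: for $\eta\neq0$, the potential $Q$ acts as a wall at $b=-\infty$.

The integrand is thus dominated by $\|\langle b\rangle^{-1}e^{pb}\tilde f(s)\|$, for each $p\in(0,p_0)$. So $\langle\tilde U(t),h\rangle$ has a Laplace transform throughout the strip, equal to $\langle\hat f(\zeta),(H+\mu^2)^{-1}h\rangle$. In terms of the Bessel functions $I(b)=I_\mu(|\eta|e^{-b})$ and $K(b)=K_\mu(|\eta|e^{-b})$, this reads
$$\hat U(\zeta,b,\eta)=I(b)\int_{-\infty}^bK\hat f\,db'+K(b)\int_b^\infty I\hat f\,db'.\tag{14}$$
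Locally uniformly in $\zeta$ and $\eta\ne0$, we have
$$\begin{aligned}&|I|\lesssim e^{-b\operatorname{Re}\mu},&&|K|\lesssim e^{b\operatorname{Re}\mu}&&(b\ge0),\\&|I|\lesssim\exp(|\eta|e^{-b}),&&|K|\lesssim\exp(-|\eta|e^{-b})&&(b\le0).\end{aligned}\tag{15}$$
Hence $\hat U$ and $\partial_b\hat U$ are holomorphic in $\zeta$, with values in $L^2_{\rm loc}(\mathbb R\times\{\eta\neq0\})$.

**Step 2: the tail vanishes.** On the region $\{\Lambda>0\}$, the integral
$$A(\zeta,\eta)=\int_{-\infty}^\infty K(b)\hat f(\zeta,b,\eta)\,db$$
converges and is holomorphic in $\zeta$. We claim that $A=0$.

Each component of this region borders one of the real rays $|\tau|>\kappa/\sqrt{1-v^2}$. A holomorphic function whose distributional boundary value vanishes on an interval is zero [H, §3.1]. It therefore suffices to show that
$$\iint A(\tau+i\epsilon,\eta)\,a(\tau,\eta)\,d\tau\,d\eta\to0\qquad(\epsilon\downarrow0)$$
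for test functions $a$ supported over these rays, with $\eta\neq0$. This integral equals $\int\langle\tilde f(t),\Psi_\epsilon(t)\rangle\,dt$, where
$$\Psi_\epsilon(t,b,\eta)=\int e^{i(\tau+i\epsilon)t}K_{\mu(\tau+i\epsilon)}(|\eta|e^{-b})\,a(\tau,\eta)\,d\tau.$$
The limit $\Psi_0$ is a free wave of finite energy, so $\int\langle\tilde f,\Psi_0\rangle\,dt=0$ by (11). It remains to dominate $\Psi_\epsilon$.

On the rays, $\mu$ is imaginary and $|\mu'|=|\tau|/\sqrt{\tau^2-\kappa^2}<1/v$. Choose $v<v_1<v_2$ such that $|\mu'|\le1/v_2$ near the support of $a$. There, for $b\ge0$, we can write $K=a_+e^{\mu b}+a_-e^{-\mu b}$, where $a_\pm$ are bounded and holomorphic in $\zeta$. We distinguish three regions.

- *$0\le b\le v_1t$.* The phases $i\zeta t\pm\mu b$ have nonpositive real part, and their derivatives have modulus at least $(1-v_1/v_2)t$. Integration by parts gives $|\Psi_\epsilon|\lesssim\langle t\rangle^{-3}$.
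- *$b\ge\max(0,v_1t)$.* Here $|\Psi_\epsilon|\lesssim e^{C\epsilon(|t|+b)}$, while $\psi\gtrsim|t|+b$.
- *$b\le0$.* Integration by parts and (15) give $|\Psi_\epsilon|\lesssim e^{-\epsilon t}\langle t\rangle^{-2}e^{2b}\le e^{\epsilon\psi/v}\langle t\rangle^{-2}e^{b}$.

In all cases $|\Psi_\epsilon|\lesssim(1+e^{\delta_1\psi})\langle t\rangle^{-2}\langle b\rangle^{-1}$ for small $\epsilon$. The claim follows from (a) by dominated convergence.

**Step 3: decay for fixed $\zeta$ and $\eta$.** Let $\Lambda(\zeta)\neq0$. We claim that $\langle b\rangle^{-1}e^{pb}\hat U\in L^2(db)$ for almost every $\eta$.

On $b\le0$, this follows from (15), since the kernel of (14) is $O(e^{-N|b-b'|})$ for all $N$ when $b,b'\le0$. On $b\ge0$, the second term of (14) is handled by (15) and Young's inequality. So is the first term if $\operatorname{Re}\mu>p$. If $\operatorname{Re}\mu<p$, Step 2 lets us replace $\int_{-\infty}^b$ by $-\int_b^\infty$, and Young's inequality applies again.

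**Step 4: uniform bounds.** Since $(H+\mu^2)\hat U=\hat f$, Step 3 allows us to apply Lemma A.2 to $e^{pb}\hat U$. We integrate the result in $\eta$. For $p\ge p_1$, Plancherel's formula in $\tau$ gives (12).

For $p$ in a compact subset of $(0,p_0)$, we get
$$\|\langle b\rangle^{-1}e^{pb}\hat U(\zeta)\|_{H^1}\lesssim(1+|\Lambda(\zeta)|^{-2})\|\Theta(\zeta)\|.\tag{16}$$
It remains to remove the singularity on the ellipse $\Lambda=0$. Let $Z(\zeta)=\langle b\rangle^{-1}e^{-i\zeta b/v}\hat U(\zeta)$, and let $\|Z\|_E$ be its $H^1$ norm over a compact set $E\subset\mathbb R\times\{\eta\ne0\}$. The function $\|Z\|_E^{1/4}$ is subharmonic. By (16), it is locally $O(1+|\Lambda|^{-1/2})$, uniformly in $E$, and this majorant is locally integrable.

The sub-mean value inequality shows that the left side of (16) is locally bounded. For large $|\tau|$, it is $O(\|\Theta(\zeta)\|)$. It is therefore square integrable in $\tau$, and we conclude by Plancherel's formula. ∎

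## 5. Scattering outside cones

**Theorem 5.1.** *Every bounded solution of (1) on $[0,\infty)$ satisfies (3). In Theorem 3.4, $d(o,g_{j,k}o)=o(t_k)$ for every $j$.*

*Proof.* **Step 1: the centers move sublinearly.** Let $\epsilon>0$ be so small that, by (7), the bound $\sup_{x\in A}\|f\|_{L^2(B(x,1))}\le\epsilon$ implies $\|f\|_{Y(A)}\le\varepsilon_1$. Consider the closed set
$$\Sigma=\{(t,x):t\ge0,\ \|u(t)\|_{L^2(B(x,1))}\ge\epsilon\}.$$
By Lemma 3.3(iv), $r\le t+C$ on $\Sigma$. Suppose that $r-v_0t$ is not bounded above on $\Sigma$, for some $v_0>0$.

Let $(t_k,x_k)$ maximize $r-v_0t-t^2/k$ on $\Sigma$. The maximum tends to infinity. Hence $t_k\to\infty$, $r(x_k)\to\infty$, and $t_k/k$ is bounded. On $\Sigma$,
$$r(x)-r(x_k)\le v_k(t-t_k)+\frac{(t-t_k)^2}k,\qquad v_k=v_0+\frac{2t_k}k.$$
We may assume that $v_k\to v\ge v_0$. Choose isometries $g_k$ such that $g_ko=x_k$ and $r(g_kx)-r(x_k)\to b(x)$ locally uniformly.

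Let $U$ be the nonradiative limit given by Lemma 3.3(ii). It satisfies $\|U(0)\|_{L^2(B(o,1))}\ge\epsilon$, and $\|U(t)\|_{L^2(B(x,1))}\le\epsilon$ whenever $b(x)>vt$. This contradicts Theorem 4.1.

As $\epsilon$ and $v_0$ are arbitrarily small, (7) yields
$$\|u(t)\|_{Y(\{r>\varepsilon t\})}\to0\qquad\text{for every }\varepsilon>0.\tag{17}$$
Since each $U_j$ is nonzero, the claim on $g_{j,k}$ follows.

**Step 2: the exterior source.** Fix $\varepsilon>0$. Let $\omega=\exp(\delta\min(r-\varepsilon t/2,0))$ and $y(t)=\|\omega u(t)\|_Y$. By (6) and (17), applied on $\{r>\varepsilon t/4\}$,
$$\|\omega F(u(t))\|_{q'}\le o(1)\,y(t)+Ce^{-\delta\varepsilon t/4}.$$
The weight $\omega$ is nonincreasing in $t$. By Duhamel's formula and Lemma 2.1(ii), $y$ is bounded by the $Y$ norm of a free wave plus $C\,\ell*\|\omega F(u)\|_{q'}$. By (8) and Young's inequality, $y\in L^2(0,\infty)$.

Hence $f_1=1_{\{r>\varepsilon t/2\}}F(u)$ belongs to $L^2L^{q'}$. By the dual of (8),
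$$\phi'=\vec u(0)-\phi_++\int_0^\infty\mathcal W(-s)(0,f_1(s))\,ds$$
converges in $H^{1-\sigma/2}\times H^{-\sigma/2}$.

**Step 3: conclusion.** Let $\vec w=\vec u-\vec u_+$. Let $\chi_0\in C_c^\infty(-\lambda_0,\lambda_0)$ be even, with values in $[0,1]$ and equal to 1 near 0, where $\lambda_0\le\varepsilon\kappa/4$. By Theorem 3.4 and Step 1, $(1-\chi_0)(D_0)\vec w(t)\to0$ in the energy norm on $\{r>\varepsilon t\}$.

For the low frequencies, write $f_2=F(u)-f_1$. Then
$$\chi_0(D_0)\vec w(t)=\mathcal W(t)\chi_0(D_0)\phi'+o(1)+\int_0^t\chi_0(D_0)\mathcal W(t-s)(0,f_2(s))\,ds.$$
The source $f_2(s)$ is bounded in $L^2$ and supported in $\{r\le\varepsilon t/2\}$. The multipliers acting on it have group velocity at most $\varepsilon/4$. Their Fourier transforms are therefore $O(|s'|^{-\infty})$, with all derivatives, for $|s'|\ge\varepsilon t/2$.

Express these multipliers as superpositions of the operators $S_0(s')$, which map $L^2$ to $H^1$ with norm $O(1+|s'|)$. By finite propagation speed, the last integral is $O(t^{-\infty})$ on $\{r>\varepsilon t\}$. Thus
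$$\limsup_{t\to\infty}\|\vec w(t)\|_{H^1\times L^2(\{r>\varepsilon t\})}\lesssim\|\chi_0(D_0)\phi'\|_{\mathcal H},$$
and the right side tends to 0 with $\lambda_0$. ∎

**Corollary 5.2.** (i) *There are no traveling solitons. More precisely, if $\vec u(t)\circ g(t)$ stays in a compact subset of $\mathcal H\smallsetminus\{0\}$ for $t\ge0$, with isometries $g(t)$, then $d(o,g(t)o)=o(t)$.*

(ii) *Let $F(u)=|u|^{\gamma-1}u$, with $1<\gamma\le\frac n{n-2}$ if $n\ge3$ and $1<\gamma\le5$ if $n=2$. Every solution with data in $\mathcal H$ either blows up in finite positive time or satisfies the conclusions of Theorems 3.4 and 5.1.*

*Proof.* In (i), we have $u_+=0$ by (9), and we apply (3).

For (ii), we must show that global solutions are bounded. We follow Cazenave [C]. If $E$ is the conserved energy and $y=\|u\|_2^2$, then
$$y''=(\gamma+3)\|\partial_tu\|_2^2+(\gamma-1)\|Du\|_2^2-2(\gamma+1)E .$$
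Suppose that $y'>0$ and $(\gamma-1)\kappa^2y>2(\gamma+1)E$ at some time. Then $y^{-(\gamma-1)/4}$ is positive, decreasing and concave from that time on, which is impossible.

So $y$ is bounded. As $y''$ is bounded below, $y'$ is bounded too, and $\int_t^{t+1}\|\vec u\|^2_{\mathcal H}\lesssim1$. Finally $\|F(u)\|_2\lesssim1+\|\vec u\|_{\mathcal H}^3$. For $n=2$, this uses conservation of energy and $\|u\|_{2\gamma}^{2\gamma}\lesssim\|u\|_{\gamma+1}^{\gamma+1}\|u\|_{H^1}^{\gamma-1}$. Gronwall's lemma on intervals of length 2 concludes the proof. ∎

## 6. Soliton resolution for generic nonlinearities

From now on $u$ is real valued. We start with an example modeled on the sine–Gordon breather.

**Proposition 6.1.** *Let $n=2$, $\omega>0$ and $\kappa^2=\omega^2+\frac14$. Then*
$$U(t,x)=\arctan\frac{\sin\omega t}{\omega\cosh r}$$
*is a nonradiative solution of (1) with $F(u)=\omega^2(u-\sin u\cos u)+2(1+\omega^2)\sin^3u\cos u$.*

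*Proof.* For $\theta=\tan U$, we compute
$$(\partial_t^2-\Delta)\theta=-\omega^2\theta+\frac{2\theta}{\cosh^2r},\qquad(\partial_t\theta)^2-|\nabla\theta|^2=\frac{1+\theta^2}{\cosh^2r}-(1+\omega^2)\theta^2.$$
Therefore
$$(\partial_t^2-\Delta)U=-\frac{\omega^2\theta}{1+\theta^2}+\frac{2(1+\omega^2)\theta^3}{(1+\theta^2)^2},$$
which is (1). The solution is periodic and, together with its derivatives, is $O(e^{-r})$. Its orbit is thus compact in $\mathcal H$. ∎

Let $F_0(x,u)$ be smooth and satisfy (2) with $\gamma_0=2$. Assume that all its derivatives are bounded when $u$ is bounded. An example is $F_0=u^3$. Let $\mathcal G$ be the Fréchet space of smooth functions $G(x,u)$, bounded with all their derivatives, such that $G=\partial_uG=0$ at $u=0$.

**Theorem 6.2.** *Let $n=2$ or $3$, and let $F=F_0+G$. For $G$ in a dense $G_\delta$ subset of $\mathcal G$, every nonradiative solution associated with a limit nonlinearity of $F$ is independent of $t$. Consequently, for every bounded solution, the profiles in Theorem 3.4 are stationary:*
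$$\vec u(t_k)=\vec u_+(t_k)+\sum_{j=1}^J(U_j\circ g_{j,k}^{-1},0)+\vec R_k,\qquad D^2U_j=F_j(x,U_j).$$

The idea is to add to $F$ an array of tiny antennas, which convert any variation in time into high frequency radiation.

*Proof.* **Step 1: regularity.** Let $U$ be nonradiative and bounded by $M$, for a limit nonlinearity $F'$ of $F$. Since $V(U)$ is bounded in $L^3$, $F'(U)$ is bounded in $H^{1,6/5}$. By (10) and Lemma 2.1(i) with exponent 6, $U$ is bounded in $H^{2/3,6}$. In particular, the norms $\|U(t)\|_{L^\infty(B_i)}$ are bounded in $\ell^6$.

Set $X_s=\sup_t\|U(t)\|_{H^{s,q}}$. We apply Moser's estimates on each ball, recalling that $F'=O(u^2)$. We then sum, using Hölder's inequality and the localization principle for $H^{s,p}$ [Tr, Ch. 7]. This gives
$$\|F'(U(t))\|_{H^{s,q'}}\lesssim X_s\qquad(s\ge0).\tag{18}$$
By (10), $X_{s+1-\sigma}\lesssim X_s$. So $U$ is smooth, with time derivatives controlled by the equation. In particular $\|U\|_{C^2(\mathbb R\times\mathbb H^n)}\le C_1$, where $C_1$ depends only on $M$, $F_0$ and finitely many derivatives of $G$.

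**Step 2: Baire's theorem.** Let $\mathcal O(M,\epsilon)$ be the set of $G$ such that $|U\partial_tU|(0,o)<\epsilon$ for all $U$ as in Step 1. It is open, by Lemma 3.3(i) and the $C^2$ bound.

Suppose that $G$ belongs to all the sets $\mathcal O(M,1/M)$, $M\in\mathbb N$. Then $U\partial_tU\equiv0$ by invariance under time translations and isometries, so $U$ is stationary. It remains to prove that $\mathcal O(M,\epsilon)$ is dense.

Suppose that a $C^l$ ball around some $G$ misses this set. We may take $l$ so large that $C_1$ is uniform on the ball. Let $F=F_0+G$, and make the following choices.

- $d_0>0$ is so small that $|U\partial_tU|(0,o)\ge\epsilon$ implies $|U\partial_tU|(0,x)\ge\epsilon/2$ for $r(x)\le d_0$.
- $\{x_i\}$ is a maximal $d_0$-separated subset of $\mathbb H^n$.
- $\chi\in C_c^\infty(\mathbb R\smallsetminus\{0\})$ equals 1 for $\epsilon/(4C_1)\le|u|\le2C_1$.
- $a\in C_c^\infty(-c_1,c_1)$ is nonnegative and equals 1 near 0, with $c_1=1/(10C_1)$.

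Fix an integer $j>l+\frac n2$, and set
$$G_N(x,u)=N^{\frac n2-j}\sum_ia(Nd(x,x_i))\,\chi(u)\sin Nu.$$
Then $G_N\to0$ in $C^l$. For each large $N$, there is thus a nonradiative solution $U=U_N$, bounded by $M$, with $|U\partial_tU|(0,o)\ge\epsilon$. Its nonlinearity is $F'+G_N$, where $F'$ is a limit nonlinearity of $F$ and $\{x_i\}$ has been replaced by a limit of its translates. After an isometry,
$$x_0=o,\qquad\frac\epsilon{2C_1}\le|U(0,o)|,\ |\partial_tU(0,o)|\le C_1 .$$

**Step 3: uniform regularity.** Call $x_i$ *active* on a time interval if $\chi(U)$ does not vanish identically there on $B(x_i,c_1/N)$. The function $U$ is Lipschitz and bounded in $L^\infty L^2$. Hence the number of points active on a unit interval is uniformly bounded.

Rescale each ball $B(x_i,c_1/N)$ by the factor $N$. The function $N(U-U(t,x_i))$ is bounded there, and Moser's estimate gives $\|G_N(U(t))\|_{H^{j,q'}}\lesssim1+X_j$. Together with (18) and (10), this yields $X_{j+1-\sigma}\lesssim1+X_j$. These quantities are finite by Step 1, and $X_0\lesssim1$. By interpolation, uniformly in $N$,
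$$X_{j+1-\sigma}+\sup_t\|F'(U(t))\|_{H^{j+1-\sigma,q'}}\lesssim1.\tag{19}$$

**Step 4: the antenna at $o$ radiates.** We use the spherical functions $\varphi_\lambda$ and the Harish-Chandra function $\mathbf c$, as recalled in [AP, §2]. Let
$$B=N^{3/5},\qquad\tau_N=N\partial_tU(0,o),\qquad\lambda(\tau)=\sqrt{\tau^2-\kappa^2}.$$
Pick $h\in C_c^\infty(\mathbb R)$ with $h(0)=1$, and consider the free wave
$$\Psi(t,x)=\int e^{-i(\tau_N+Bs)t}\,\varphi_{\lambda(\tau_N+Bs)}(r)\,h(s)\,ds.$$
By (11), $\iint(F'(U)+G_N(U))\,\Psi\,dx\,dt=0$. We estimate three contributions to this integral.

*The smooth part.* Since $|\mathbf c(\lambda)|\asymp N^{-\rho}$, Plancherel's formula gives $\|\Psi(t)\|_2\lesssim N^{-\rho}B^{-1/2}$. By Sobolev embedding, $\|\Psi(t)\|_{H^{-s,q}}\lesssim N^{n\beta-s-\rho}B^{-1/2}$. We use this for $|t|\le N^{1/100}$.

For larger $|t|$, recall that $\varphi_\lambda(r)$ is the Fourier transform of a positive measure on $[-r,r]$, of mass $\varphi_0(r)\lesssim(1+r)e^{-\rho r}$. Thus $|\Psi|\lesssim\varphi_0(r)$, with an extra factor $|t|^{-\infty}$ when $r\le|t|/2$. It follows that $\|\Psi(t)\|_q\lesssim|t|^{-\infty}$, uniformly in $N$. Since $n\beta+\sigma\le0.07$, (19) gives
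$$\Big|\iint F'(U)\Psi\Big|\lesssim N^{-j-\frac n2-0.72}.$$

*The antennas $x_i\ne o$.* For $r\ge d_0/2$, the Harish-Chandra expansion expresses $\varphi_\lambda(r)$ as a sum of terms $e^{-\rho r\pm i\lambda r}$ multiplied by symbols of order $-\rho$. Two integrations by parts give
$$|\Psi|\lesssim N^{-\rho}(1+r)^2e^{-\rho r}\langle B(|t|-r)\rangle^{-2}.$$
The integral of the right side over $[k,k+1]$ is $O(N^{-\rho}B^{-1}\langle k\rangle^{-2})$, uniformly in $r$. Summing over the active points and over $k\in\mathbb Z$, we get a contribution $O(N^{-j-\frac n2-\rho}B^{-1})$.

*The antenna at $o$.* For $r\le c_1/N$, the bounds $|\partial_\lambda^k\varphi_\lambda(r)|\le r^k$ give
$$\Psi=e^{-i\tau_Nt}\Big(\hat h(Bt)\,\varphi_{\lambda(\tau_N)}(r)+O(B/N)\langle Bt\rangle^{-2}\Big).$$
The $C^2$ bound gives
$$NU(t,x)=NU(0,x)+\tau_Nt+O(Nt^2+|t|).$$
Since $N/B^2\to0$, the last error is negligible on the time scale $1/B$. On that scale $\chi(U)=1$. Of the two exponentials in $\sin NU$, only $e^{iNU}$ resonates with $\Psi$. The contribution therefore has modulus
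$$N^{\frac n2-j}B^{-1}\Big(\pi\Big|\int a(Nr)\,e^{iNU(0,x)}\varphi_{\lambda(\tau_N)}(r)\,dx\Big|+o(N^{-n})\Big).$$
By the choice of $c_1$, the phase varies by at most $\frac15$ on the support, and $\varphi_{\lambda(\tau_N)}\ge\frac12$ there. The modulus is thus $\gtrsim N^{-j-\frac n2-0.6}$.

For large $N$, the third contribution exceeds the other two, which contradicts (11). ∎

## Appendix A

We gather two lemmata on the operator $H=-\partial_b^2+Q$, where $Q=|\eta|^2e^{-2b}$.

**Lemma A.1.** *If $h$ belongs to the domain of every power of $H$, then $\|Q^{k/2}h\|\lesssim\sum_{l\le k}\|H^lh\|$ for all $k\in\mathbb N$.*

*Proof.* Let $\omega=\min(Q^{k/2},R)$. Since $|\omega'|\le k\omega$,
$$\operatorname{Re}\langle Hh,\omega^2h\rangle\ge\int(Q-k^2)|\omega h|^2.$$
Letting $R\to\infty$ gives $\|Q^{(k+1)/2}h\|\lesssim\|Q^{k/2}Hh\|+\|Q^{k/2}h\|$. We conclude by induction. ∎

**Lemma A.2.** *Let $\zeta=\tau+ipv$, $\mu$ and $\Lambda\neq0$ be as in Section 4. Set*
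$$T=-(\partial_b-p)^2+Q+\mu^2,\qquad|||z|||=(1+p)\|z\|+\|z'\|+\|Q^{1/2}z\|.$$
*If $\langle b\rangle^{-1}z$ and $\langle b\rangle^{-1}Tz$ belong to $L^2(\mathbb R)$, then*
$$|||\langle b\rangle^{-1}z|||\le C(\zeta)\,\|\langle b\rangle^{-1}Tz\|,$$
*uniformly in $\eta$. Here $C(\zeta)\lesssim p^{-1/2}$ for large $p$, and $C(\zeta)\lesssim1+|\Lambda|^{-2}$ for $p$ in compact subsets of $(0,\infty)$.*

*Proof.* Assume first that $z$ has compact support. The symmetric and antisymmetric parts of $T$ are
$$T_+=-\partial_b^2+Q+\kappa^2-\tau^2-(1-v^2)p^2,\qquad T_-=2p(\partial_b-i\tau v).$$
Let $z_1=z'-i\tau vz$. Since $Q'=-2Q$,
$$\|Tz\|^2=\|T_+z\|^2+4p^2\|z_1\|^2+4p\|Q^{1/2}z\|^2.$$
Moreover
$$\Lambda\|z\|^2=2\operatorname{Re}\langle i\tau vz,z_1\rangle+\|z_1\|^2+\|Q^{1/2}z\|^2-\langle T_+z,z\rangle.$$
Hence
$$|\Lambda|\,\|z\|^2\le\Big(1+\frac{|\tau|}p\Big)\|Tz\|\,\|z\|+\Big(\frac1{p^2}+\frac1p\Big)\|Tz\|^2.$$
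As $\|z'\|\le|\tau|\|z\|+\|z_1\|$, we obtain $|||z|||\le C_0\|Tz\|$. Here $C_0\lesssim p^{-1/2}$ for large $p$, and $C_0\lesssim1+|\Lambda|^{-1}$ for $p$ in compact sets.

In the general case, pair $Tz$ with $\langle b\rangle^{-2}\chi(b/R)^2z$, where $\chi$ is a cutoff, and let $R\to\infty$. This shows that $|||\langle b\rangle^{-1}z|||<\infty$. By truncation, the estimate above then applies to $\omega z$, where $\omega=\langle\epsilon b\rangle^{-1}$ and $0<\epsilon\le1$. Commuting $T$ and $\omega$ gives
$$|||\omega z|||\le C_0\big(\|\omega Tz\|+C\epsilon\,|||\omega z|||\big).$$
Choose $\epsilon=\min(1,(2CC_0)^{-1})$ and use $\langle b\rangle^{-1}\le\omega\le\epsilon^{-1}\langle b\rangle^{-1}$. ∎
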